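\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\tox}{\xrightarrow{\,x\,}}
\newcommand{\sd}{\,\triangle\,}

\title{De Giorgi's structure theorem on Wiener spaces and on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
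\maketitle

\begin{abstract}
We prove that a set of finite perimeter in an abstract Wiener space has density $1/2$ and blows up to a half-space at almost every point with respect to its perimeter measure. The limits are taken over all scales. Previously they were known in the mean, and hence along subsequences. We deduce Federer's density theorem and the Lipschitz rectifiability of the boundary.

The same results are proven on every $\RCD(K,\infty)$ space. They follow from a dimension-free monotonicity formula for the heat flow of an indicator function.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting}

De Giorgi's theorem \cite{DG} says that a set of finite perimeter in $\R^n$, magnified around almost any point of its boundary, converges to a half-space. The rectifiability of the boundary and the fine properties of $BV$ functions rest on it. Its proof uses the Besicovitch differentiation theorem and the compactness of blow-ups, and both tools are lost in infinite dimensions.

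On Wiener spaces, the theory of $BV$ functions goes back to Fukushima \& Hino \cite{FH} and to Ambrosio, Maniglia, Miranda \& Pallara \cite{AMMP}. Hino \cite{Hi} represented the perimeter by a Hausdorff--Gauss measure. Ambrosio \& Figalli \cite{AF} proposed to measure densities with the Ornstein--Uhlenbeck kernel instead of balls.

On $\RCD(K,N)$ spaces with $N<\infty$, De Giorgi's theorem is due to Ambrosio, Bru\`e \& Semola \cite{ABS} and Bru\`e, Pasqualetto \& Semola \cite{BPS}. For $N=\infty$, Brena \& Gigli \cite{BG} constructed the unit normal, but their results on fine properties require $N<\infty$.

\medskip

We treat both theories at once. The space $(X,d,m)$ and its heat kernel measures $\nu_{x,t}$ will be of one of the following two types.
\begin{itemize}
\item[\bf(A1.a)] $(X,d,m)$ is an $\RCD(K,\infty)$ space with full support, and $\nu_{x,t}$ is the heat flow started at $\delta_x$ \cite{AGS,AGMR}. The measure $m$ may be infinite.
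\item[\bf(A1.b)] $X$ is a separable Banach space and $m$ is a nondegenerate centered Gaussian measure with Cameron--Martin space $H$. We put $d(x,y)=|x-y|_H\in[0,\infty]$, and $\nu_{x,t}$ is the image of $m$ under $z\mapsto e^{-t}x+\sqrt{1-e^{-2t}}\,z$.
\end{itemize}
We call these cases (a) and (b). In case (b), topological notions refer to the norm of $X$, and ``Lipschitz'' means Borel and Lipschitz with respect to $d$.

We write $P_tv(x)=\int v\,d\nu_{x,t}$, which for bounded Borel $v$ is defined at \emph{every} point, and $\hat P_t\lambda=\int\nu_{x,t}\,d\lambda(x)$. The associated Dirichlet form is $\E(v)=\int\Gamma(v)\,dm$, with domain $\F$, generator $\Delta$ and $\Gamma(v)=|\nabla v|^2$. The space of test functions is
\[
\T=\{g\in\mathcal D(\Delta)\cap\Lip_b(X):\Delta g\in\F\cap L^\infty\}\ \text{ in case (a)},\qquad \T=X^*\ \text{ in case (b)}.
\]

Let $\cP$ be the class of Borel sets of finite measure and finite perimeter, in the sense of \cite{Mi} in case (a) and of \cite{FH,AMMP} in case (b). Each $E\in\cP$ has a finite perimeter measure $\mu_E$ and an inner normal $n_E$, with $|n_E|=1$ $\mu_E$-a.e., such that
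\begin{equation}\label{GG}
\int_E\big(\Gamma(\psi,g)+\psi\,\Delta g\big)\,dm=-\int\psi\,\langle n_E,\nabla g\rangle\,d\mu_E\qquad\forall g\in\T.
\end{equation}
In case (b), $n_E$ takes values in $H$ and $\psi$ is smooth and cylindrical. In case (a), $\psi\in\T$, and \eqref{GG} is the Gauss--Green formula of \cite{BG}. There $\mu_E$ does not charge sets of capacity zero, $\langle\nabla g,\nabla g'\rangle$ denotes the quasi-continuous version of $\Gamma(g,g')\in\F$, and $n_E$ belongs to the capacitary tangent module of \cite{DGP}, which is generated by gradients of test functions. So in both cases there is a countable set $\T_0\subset\T$ with
\begin{equation}\label{dense}
\inf_{g\in\T_0}|n_E-\nabla g|=0\qquad\mu_E\text{-a.e.}
\end{equation}

In case (b), the blow-ups of $E$ at $x$ and the candidate for their limit are
\[
E_{x,t}=\big\{z: e^{-t}x+\sqrt{1-e^{-2t}}\,z\in E\big\},\qquad H_x=\big\{z:\widehat{n_E(x)}(z)>0\big\},
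\]
where $\hat h$ is the measurable linear functional associated with $h\in H$. The following is known.

\begin{thm}[\cite{AF,AFR,AMP}]\label{old}
Assume {\bf(A1.b)} and let $E\in\cP$. Then:
\begin{enumerate}
\item[\bf(i)] $P_t1_E\to\frac12$ in $L^2(\mu_E)$ as $t\to0$.
\item[\bf(ii)] $\int m(E_{x,t}\sd H_x)\,d\mu_E(x)\to0$ as $t\to0$.
\item[\bf(iii)] $\mu_E$ is concentrated on countably many graphs of $W^{1,1}$ functions.
\end{enumerate}
\end{thm}

Assertions (i) and (ii) give convergence at $\mu_E$-a.e.\ point only along sequences $t_i\to0$ that depend on $E$. Accordingly, the points of density $1/2$ in \cite{AF} and the fine properties in \cite{AMP2} are defined through such sequences. To our knowledge it has remained open whether the limits exist pointwise, as they do in De Giorgi's theorem. Whether the graphs in (iii) can be taken Lipschitz was left open in \cite{AMP}. The Lusin--Lipschitz approximation of \cite{ABT} does not answer this, since it needs an exponent $p>1$.

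\subsection{Summary of the main results}

Let $\cS$ be the smallest Borel measure that dominates $\mu_F$ for all $F\in\cP$. It depends only on the space, and a Borel set is $\cS$-null if and only if it is $\mu_F$-null for every $F\in\cP$. For $\theta\in[0,1]$ put
\[
E^\theta=\Big\{x\in X:\lim_{t\to0}P_t1_E(x)=\theta\Big\}.
\]

\begin{thm}\label{main}
Assume {\bf(A1.a)} or {\bf(A1.b)} and let $E\in\cP$. Then:
\begin{enumerate}
\item[\bf(i)] $\mu_E$-a.e.\ point belongs to $E^{1/2}$.
\item[\bf(ii)] For each $g\in\T$ and $\mu_E$-a.e.\ $x$ with $|\nabla g|(x)>0$,
\begin{equation}\label{angle}
\lim_{t\to0}\nu_{x,t}\big(E\sd\{g>g(x)\}\big)=\frac1\pi\arccos\frac{\langle n_E,\nabla g\rangle(x)}{|\nabla g|(x)}.
\end{equation}
\item[\bf(iii)] $\cS$-a.e.\ point belongs to $E^0\cup E^{1/2}\cup E^1$, and $\mu_E$ is the restriction of $\cS$ to $E^{1/2}$.
\item[\bf(iv)] For each $\eps>0$ there are compact sets $S_k$ covering $\mu_E$-almost all of $X$, and $g_k\in\T$, such that for all $x,y\in S_k$
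\[
|n_E-\nabla g_k|(x)\le\eps,\qquad |g_k(x)-g_k(y)|\le\eps\,d(x,y).
\]
\end{enumerate}
\end{thm}

By \eqref{dense}, the right hand side of \eqref{angle} can be made arbitrarily small. Thus (ii) says that $E$ is asymptotically a half-space with normal $n_E(x)$. On Wiener spaces this takes the classical form. An \emph{$L$-Lipschitz hypersurface} is a set $\{z+\ell(z)e:z\in\ker g\}$, where $0\ne g\in X^*$, $e=\nabla g/|\nabla g|$, and $\ell:\ker g\to\R$ is $L$-Lipschitz.

\begin{cor}\label{wiener}
Assume {\bf(A1.b)} and let $E\in\cP$. Then:
\begin{enumerate}
\item[\bf(i)] $\lim_{t\to0}m(E_{x,t}\sd H_x)=0$ for $\mu_E$-a.e.\ $x$.
\item[\bf(ii)] For each $L>0$, $\mu_E$ is concentrated on countably many $L$-Lipschitz hypersurfaces.
\end{enumerate}
\end{cor}

\begin{cor}\label{BV}
Assume {\bf(A1.a)} or {\bf(A1.b)} and let $v$ be a Borel function in $BV(X)$. For $\cS$-a.e.\ $x$ there are $v^-(x)\le v^+(x)$ in $[-\infty,\infty]$ such that the law of $v$ under $\nu_{x,t}$ converges weakly to $\frac12(\delta_{v^-(x)}+\delta_{v^+(x)})$ as $t\to0$.
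\end{cor}

The {\bf proof} builds on the approach of Kopfer \& Sturm \cite{KS}. They derive upper and lower local functional inequalities from one interpolation identity along the heat flow, and they recover second order information from the defects of these inequalities at small times. We apply this idea to $u_t=P_t1_E$, with the Gaussian isoperimetric function in place of $z^2$ or $z\log z$.

In Section 2 we show that the resulting upper and lower inequalities are asymptotically sharp at $\mu_E$-a.e.\ point, and that their defect enters a monotonicity formula. Section 3 deduces (i) from this formula. In Section 4 the local Poincar\'e inequality leads from (i) to (ii). Section 5 contains the proof of (iii), and the step from (ii) to (iv) by means of the dimension independent Harnack inequality.

\begin{remark}
a) Sharpness of the local inequalities does not by itself locate the boundary. Take $X=\R$, $m=e^{cx}dx$ with $c<0$, and $E=(0,\infty)$. Both inequalities in \eqref{E5} below are then equalities, yet $u_t(0)=\Phi(c\sqrt{t/2})$, where $\Phi$ is the normal distribution function. One has to exclude that such a drift, of size $t^{-1/2}$, recurs at infinitely many scales. This is the purpose of the monotonicity formula, Theorem \ref{mono}, which is the main new ingredient.

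b) The two local isoperimetric inequalities are due to Bakry \& Ledoux \cite{BL}. Equality in the $L^1$-gradient estimate was used to identify blow-ups in \cite{ABS}. The near linearity of $\Phi^{-1}(u_t)$ was exploited by Mossel \& Neeman \cite{MN} for the stability of Gaussian isoperimetry. The use of reversed martingales for pointwise convergence of semigroups goes back to Rota \cite{Ro}. Estimate \eqref{E6} below is an analogue of Dorronsoro's square function estimate \cite{Do}.

c) We do not address the converse in Federer's theorem, that is, a criterion for finite perimeter in terms of the size of $X\setminus(E^0\cup E^1)$.
\end{remark}

\subsection{Preliminaries}

Put $\kappa=\max\{-K,0\}$ in case (a) and $\kappa=0$ in case (b). Unless stated otherwise, $C$ denotes constants depending only on $\kappa$. Let $\varphi=\Phi'$, and let $I=\varphi\circ\Phi^{-1}$ be the Gaussian isoperimetric function on $[0,1]$. It satisfies $0\le I<\frac12$, $I(0)=I(1)=0$, $I'=-\Phi^{-1}$ and $I''=-1/I$.

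\begin{lma}\label{known}
For all $t>0$, all $x,y\in X$ and all Borel sets $B$,
\begin{align}
|\nabla P_tv|&\le e^{\kappa t}P_t|\nabla v|\quad m\text{-a.e.}&&\text{for }v\in\F,\label{E1}\tag{{\bf E1}}\\
\Var_{\nu_{x,t}}(v)&\le2t\,e^{2\kappa t}P_t(\Gamma(v))(x)&&\text{for Lipschitz }v,\label{E2}\tag{{\bf E2}}\\
\nu_{x,t}(B)^2&\le\nu_{y,t}(B)\exp\Big\{\frac{e^{2\kappa t}d^2(x,y)}{2t}\Big\},\label{E3}\tag{{\bf E3}}\\
\sqrt{2t}\,|\nabla P_tv|&\le e^{\kappa t}I(P_tv)\quad m\text{-a.e.}&&\text{for }v\in L^2,\ 0\le v\le1.\label{E4}\tag{{\bf E4}}
\end{align}
\end{lma}

In case (a) these are proven in \cite{Sa}, \cite{KS}, \cite{Li} (extending \cite{Wa}) and \cite{DM} (extending \cite{BL}), respectively. Here $\nu_{x,t}\ll m$ and $P_t$ maps bounded functions to Lipschitz functions, so \eqref{E2} and \eqref{E3} hold at every point. In case (b) they are classical \cite{Bo,BL}, with $\nabla v$ in \eqref{E2} the G\^ateaux derivative along $H$.

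We also use the interpolation identity. If $G\in C^2([0,1])$, $G(0)=0$, and $v\in L^1$ takes values in $[0,1]$, then
\begin{equation}\label{interp}
G(P_tv)-P_tG(v)=-\int_0^tP_{t-r}\big(G''(P_rv)\,\Gamma(P_rv)\big)\,dr\qquad m\text{-a.e.}
\end{equation}
It follows by differentiating $r\mapsto\int G(P_rv)\,P_{t-r}\psi\,dm$ for $\psi\in\F\cap L^\infty$, as in \cite[Sections 2 and 3]{KS}.

\begin{lma}\label{basic}
Let $E\in\cP$ and $u_t=P_t1_E$.
\begin{enumerate}
\item $\hat P_t\mu_E=\rho_t\,m$ for some $\rho_t\in L^1$, and $|\nabla u_t|\le e^{\kappa t}\rho_t$ $m$-a.e.
\item If $v_n\in\F$ and $v_n\to1_E$ in $L^1$, then $\mu_E(X)\le\liminf_n\int|\nabla v_n|\,dm$.
\item For $m$-a.e.\ $y$, the map $t\mapsto u_t(y)$ is locally absolutely continuous on $(0,\infty)$ with derivative $\Delta u_t(y)$.
\item For all $x$ outside an $\cS$-null Borel set, $t\mapsto u_t(x)$ is continuous on $(0,\infty)$.
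\end{enumerate}
\end{lma}

\begin{proof}
Assertion 2 is the lower semicontinuity of the total variation. In case (a), assertion 1 is the $BV$ form of \eqref{E1}, see \cite{GH}. In case (b), the commutation of $\nabla$ and $P_t$ gives
\begin{equation}\label{commb}
\nabla u_t\,m=e^{-t}\hat P_t(n_E\,\mu_E),
\end{equation}
so it remains to show $\hat P_t\mu_E\ll m$. For a smooth cylindrical vector field $V$, the functional $\psi\mapsto\int P_t\psi\,\langle V,n_E\rangle\,d\mu_E=-\int_E\operatorname{div}(V P_t\psi)\,dm$ is bounded on $L^2(m)$. Hence $\hat P_t(\langle V,n_E\rangle\mu_E)\ll m$. Now let $\langle V,n_E\rangle\to1$ in $L^1(\mu_E)$.

For $v\in L^2$, the curve $t\mapsto P_tv$ is $C^1$ in $L^2$ on $(0,\infty)$. It therefore has a version that is locally absolutely continuous in $t$, and the supremum of its modulus over $t\in[a,b]\subset(0,\infty)$ has $L^2$-norm at most $C_{a,b}\|v\|_2$. For assertion 3 it thus suffices to show that $t\mapsto P_tv(y)$ is continuous for a.e.\ $y$ whenever $v\in L^2$ is bounded and Borel.

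This is clear for $v\in C_b(X)$. In case (a) it follows for all $v$, since $P_av\in C_b(X)$. In case (b), suppose that it holds for $v_n$ and that $v_n\uparrow v$ boundedly. By monotone convergence,
\[
\sup_{t\in[a,b]}P_t(v-v_n)=\lim_{k\to\infty}\sup_{t\in[a,b]}P_t(v_k-v_n).
\]
This decreases in $n$ and has $L^2$-norm at most $C_{a,b}\|v-v_n\|_2$, so it tends to $0$ a.e. Thus the property holds for $v$, and the monotone class theorem applies.

Finally, let $N$ be a Borel $m$-null set containing the exceptional points of assertion 3. By assertion 1, the set of $x$ with $\nu_{x,s}(N)>0$ for some rational $s>0$ is $\cS$-null. For all other $x$, the function $a\mapsto u_{s+a}(x)=\int u_a\,d\nu_{x,s}$ is continuous for each rational $s>0$.
\end{proof}

By assertion 4, the sets $E^\theta$ are Borel up to $\cS$-null sets. In case (b) the measures $\nu_{x,t}$ may be singular with respect to $m$. However, by assertion 1, a property that holds $m$-a.e.\ also holds $\nu_{x,t}$-a.e.\ for $\cS$-a.e.\ $x$ and all rational $t>0$. We use this without further comment. For a family of functions $v_t$ we write
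\[
v_t\tox c\qquad\text{if}\qquad\nu_{x,t}\big(|v_t-c|>\eta\big)\to0\quad\text{for all }\eta>0,
\]
as $t\to0$ in a specified set of times. This set will be $\Q$ or a subset of $T_q=\{q^j:j\ge1\}$, where $q\in(0,1)\cap\Q$.

\section{The local isoperimetric inequalities}

If $E$ or its complement is $m$-null, then $\mu_E=0$ and Theorem \ref{main} follows from Lemma \ref{basic}. From now on we fix $E\in\cP$ for which this is not the case, so that $0<u_t<1$ a.e. We put
\[
\mu=\mu_E,\qquad f_t=\Phi^{-1}(u_t),\qquad h_t=\sqrt{2t}\,f_t.
\]
For a Euclidean half-space, $h_t$ is the signed distance to the boundary, for every $t$. In general, \eqref{E4} gives $|\nabla h_t|\le e^{\kappa t}$, and $h_t$ is Lipschitz. In case (b) the Lipschitz bound follows from the Cameron--Martin formula and holds on the $H$-invariant set $\{0<u_t<1\}$ of full measure. When applying \eqref{E2} we replace $h_t$ by $0$ outside this set.

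\subsection{From gradient estimate to upper and lower isoperimetric inequalities}

\begin{thm}\label{sandwich}
For all $t>0$,
\begin{equation}\label{E5}\tag{{\bf E5}}
e^{-\kappa t}\sqrt{2t}\,|\nabla u_t|\ \le\ I(u_t)\ \le\ e^{2\kappa t}\sqrt{2t}\,\rho_t\qquad m\text{-a.e.}
\end{equation}
Moreover, $M(t)=\int I(u_t)\,dm$ and $N(t)=\int I(u_t)^2\,dm$ are locally absolutely continuous, with
\begin{equation}\label{MN}
M'(t)=\int\frac{\Gamma(u_t)}{I(u_t)}\,dm,\qquad N'(t)=-2\int(f_t^2-1)\,\Gamma(u_t)\,dm.
\end{equation}
\end{thm}

\begin{proof}
The first inequality is \eqref{E4}. Let $G_k$ solve $G_k''=-\min\{1/I,k\}$ with $G_k(0)=G_k(1)=0$. Then $G_k\uparrow I$ and $G_k(1_E)=0$. By \eqref{interp} and monotone convergence,
\begin{equation}\label{Iint}
I(u_t)=\int_0^tP_{t-r}\Big(\frac{\Gamma(u_r)}{I(u_r)}\Big)\,dr.
\end{equation}
By \eqref{E4} and Lemma \ref{basic}, $\Gamma(u_r)/I(u_r)\le e^{2\kappa r}(2r)^{-1/2}\rho_r$. Since $P_{t-r}\rho_r=\rho_t$, this proves the second inequality.

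Integrating \eqref{Iint} over $X$ gives the formula for $M'$. We have $(I^2)''=2((\Phi^{-1})^2-1)$, whose modulus is at most $C/I$. So the same approximation, now with dominated convergence, gives the formula for $N'$.
\end{proof}

Since $\int\rho_t\,dm=\mu(X)$, we obtain for $t\le1$
\begin{equation}\label{sizes}
N(t)\le M(t)\le C\sqrt t\,\mu(X),\qquad \E(u_t)\le C\,t^{-1/2}\mu(X).
\end{equation}

\subsection{From isoperimetric inequalities to a monotonicity formula}

Define
\[
D_t=I(u_t)^2-2t\,\Gamma(u_t),\qquad R_t=2t\,\Delta u_t+f_t\,I(u_t).
\]
The first quantity is the defect in the lower inequality. The second measures how fast $h_t$ moves. Indeed, by Lemma \ref{basic}, for a.e.\ $y$ and as long as $0<u_t(y)<1$,
\begin{equation}\label{hdot}
\partial_th_t(y)=\frac{R_t(y)}{\sqrt{2t}\,I(u_t(y))}.
\end{equation}

\begin{thm}\label{mono}
The function
\[
W(t)=2\sqrt t\,\E(u_t)+\frac1{\sqrt t}\int\big(3I(u_t)^2+I(u_t)\big)\,dm
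\]
satisfies, for a.e.\ $t>0$,
\begin{equation}\label{Wprime}
-t^{3/2}\,W'(t)=\int R_t^2\,dm+\int\frac{D_t}{I(u_t)}\Big(\frac12+\Big(\frac32-f_t^2\Big)\varphi(f_t)\Big)\,dm.
\end{equation}
It is nonincreasing if $\kappa=0$. For every $\kappa$,
\begin{equation}\label{E6}\tag{{\bf E6}}
\int_0^1\int R_t^2\,dm\,\frac{dt}{t^{3/2}}\le C\,\mu(X).
\end{equation}
\end{thm}

\begin{proof}
We omit the index $t$ and write $I$ for $I(u)$. The function $A=II'$ on $[0,1]$ satisfies $A(0)=0$, $A(u)=-fI$ and $A'(u)=f^2-1$. By \eqref{E4}, both $A(u)^2$ and $A'(u)^2\Gamma(u)$ are bounded by $I$ times a constant depending on $t$, so they are integrable. Approximating $A$ by the primitives of $\min\{A',k\}$, we see that $A(u)\in\F$ and that the chain rule applies. Hence
\[
\int R^2\,dm=4t^2\int(\Delta u)^2\,dm+4t\int(f^2-1)\,\Gamma(u)\,dm+\int f^2I^2\,dm.
\]
On the other hand, $\frac d{dt}\E(u)=-2\int(\Delta u)^2\,dm$, and $tM'-\frac12M=-\frac12\int D/I\,dm$ by \eqref{MN}. Using also the formula for $N'$, we get
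\begin{align*}
t^{3/2}W'={}&-4t^2\int(\Delta u)^2\,dm+t\int\Gamma(u)\,dm-6t\int(f^2-1)\,\Gamma(u)\,dm\\
&-\frac32\int I^2\,dm-\frac12\int\frac DI\,dm.
\end{align*}
Adding the two identities gives
\begin{align*}
t^{3/2}W'+\int R^2\,dm&=\int\Big[(3-2f^2)\,t\,\Gamma(u)+\Big(f^2-\frac32\Big)I^2\Big]dm-\frac12\int\frac DI\,dm\\
&=\int\Big(f^2-\frac32\Big)D\,dm-\frac12\int\frac DI\,dm.
\end{align*}
Since $I=\varphi(f)$, this is \eqref{Wprime}.

The last factor in \eqref{Wprime} lies in $[0,2]$, because $\varphi\le0.4$ and $z^2\varphi(z)\le0.3$. By \eqref{E4}, $D\ge-(e^{2\kappa t}-1)I^2$. This proves the monotonicity for $\kappa=0$. In general, together with \eqref{sizes} it gives
\[
t^{-3/2}\int R_t^2\,dm\le-W'(t)+C\mu(X)\qquad\text{for a.e.\ }t\le1.
\]
As $0\le W\le C\mu(X)$ on $(0,1]$ by \eqref{sizes}, integration yields \eqref{E6}.
\end{proof}

\subsection{From reversed martingales to asymptotic equality}

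The next lemma replaces the Besicovitch differentiation theorem.

\begin{lma}\label{diff}
Let $\lambda$ be a finite Borel measure with $\hat P_t\lambda=\rho_t^\lambda\,m$ for all $t>0$, and let $\zeta\in L^1(\lambda)$. Write $\hat P_t(\zeta\lambda)=\rho_t^{\zeta\lambda}m$. Then for $\lambda$-a.e.\ $x$,
\[
\rho_t^{\zeta\lambda}/\rho_t^\lambda\tox\zeta(x)\qquad\text{as }t\to0\text{ in }\Q.
\]
\end{lma}

\begin{proof}
Normalize $\lambda(X)=1$. Let $(Y_t)$, for rational $t\ge0$, be the Markov process with initial law $\lambda$ and transition kernels $\nu_{x,t}$. The $\sigma$-fields $\mathcal G_t=\sigma(Y_r:r\ge t)$ increase as $t\downarrow0$. By the Markov property,
\[
\mathbb E[\zeta(Y_0)\,|\,\mathcal G_t]=\mathbb E[\zeta(Y_0)\,|\,Y_t]=(\rho_t^{\zeta\lambda}/\rho_t^\lambda)(Y_t).
\]
Since $Y_t\to Y_0$ in probability, $Y_0$ is measurable with respect to $\bigvee_{t>0}\mathcal G_t$ up to null sets. So this martingale converges a.s.\ to $\zeta(Y_0)$. For $\lambda$-a.e.\ $x$ the convergence holds a.s., hence in probability, conditionally on $Y_0=x$. The conditional law of $Y_t$ is $\nu_{x,t}$.
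\end{proof}

\begin{thm}\label{equal}
For $\mu$-a.e.\ $x$, as $t\to0$ in $\Q$,
\begin{equation}\label{sharp}
\frac{\sqrt{2t}\,\rho_t}{I(u_t)}\tox1,\qquad|\nabla h_t|\tox1,\qquad\nu_{x,t}\big(\sqrt{2t}\,\rho_t>1\big)\to0.
\end{equation}
\end{thm}

\begin{proof}
Take the process of the previous proof with $\lambda=\mu/\mu(X)$; note that $\mu\ne0$ by \eqref{E5}. Put $Z_t=e^{-\kappa t}|\nabla u_t|/\rho_t\in[0,1]$. For $s<t$, the symmetry of $P_{t-s}$ and \eqref{E1} give
\[
\mathbb E[Z_s(Y_s)\,|\,\mathcal G_t]=\frac{e^{-\kappa s}P_{t-s}|\nabla u_s|}{\rho_t}(Y_t)\ge Z_t(Y_t).
\]
Thus $Z_t(Y_t)$ is a bounded submartingale as $t$ decreases. Its expectation $e^{-\kappa t}\int|\nabla u_t|\,dm/\mu(X)$ tends to $1$ by Lemma \ref{basic}. Hence $Z_t(Y_t)\to1$ a.s., and $Z_t\tox1$ for $\mu$-a.e.\ $x$.

So the ratio of the outer terms in \eqref{E5} tends to $1$. This gives the first two claims, since $|\nabla h_t|=\sqrt{2t}\,|\nabla u_t|/I(u_t)$. The third follows from the first and $I<\frac12$.
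\end{proof}

\section{The density theorem}

For rational $t$ let $b_t(x)=\int f_t\,d\nu_{x,t}$. By \eqref{E2} and \eqref{E4}, for $\cS$-a.e.\ $x$ and all rational $t$ with $e^{4\kappa t}\le2$,
\begin{equation}\label{var}
\Var_{\nu_{x,t}}(f_t)\le2.
\end{equation}
Since $u_{2t}(x)=\int\Phi(f_t)\,d\nu_{x,t}$, Chebyshev's inequality then gives
\begin{equation}\label{cheb}
\min\{u_{2t}(x),1-u_{2t}(x)\}\le\frac8{b_t(x)^2}+\Phi\Big(-\frac{|b_t(x)|}2\Big).
\end{equation}
In particular,
\begin{equation}\label{six}
|u_{2t}(x)-\tfrac12|\le\tfrac14\quad\Longrightarrow\quad|b_t(x)|\le6.
\end{equation}

\subsection{From monotonicity formula to self-similarity}

\begin{Prop}\label{self}
For $\mu$-a.e.\ $x$ the following holds for all rational $q\in(0,1)$ and all $\Lambda\ge2$. Along every sequence $s\to0$ in $T_q$ on which $b_s(x)$ is bounded,
\[
\sup_{a\in[s/\Lambda,\Lambda s]}\Big|f_a-\sqrt{s/a}\,f_s\Big|\tox0,
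\]
where the convergence refers to the measures $\nu_{x,s}$.
\end{Prop}

\begin{proof}
It suffices to treat one $q$ and one integer $\Lambda$. For $s\in T_q$ with $\Lambda s\le1$ put
\[
J_s=\int_{s/\Lambda}^{\Lambda s}R_t^2\,\frac{dt}t,\qquad U_s=\big\{\sqrt{2s}\,\rho_s\le1\big\}.
\]
The intervals $[s/\Lambda,\Lambda s]$ have bounded overlap. Hence by \eqref{E6},
\[
\int\sum_sP_s(J_s1_{U_s})\,d\mu=\sum_s\int_{U_s}J_s\,\rho_s\,dm\le\sum_s\frac1{\sqrt{2s}}\int J_s\,dm<\infty.
\]
So $P_s(J_s1_{U_s})(x)\to0$ for $\mu$-a.e.\ $x$. As $\nu_{x,s}(U_s)\to1$ by \eqref{sharp}, we conclude that $J_s\tox0$.

Now let $B>0$, and let $y$ be a point where \eqref{hdot} holds and $|f_s(y)|\le B$. Let $a$ move away from $s$ within $[s/\Lambda,\Lambda s]$. As long as $|h_a(y)-h_s(y)|\le\sqrt{2s}$, we have $|f_a(y)|\le(B+1)\sqrt\Lambda$, and so $I(u_a(y))\ge c:=\varphi((B+1)\sqrt\Lambda)$. During this time, \eqref{hdot} and the Cauchy--Schwarz inequality give
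\[
|h_a(y)-h_s(y)|\le\frac1c\sqrt{\frac{\Lambda s}2\,J_s(y)}.
\]
If $J_s(y)<4c^2/\Lambda$, the right hand side is less than $\sqrt{2s}$. By continuity, the estimate then holds on the whole interval. Dividing by $\sqrt{2a}$, we get
\[
\sup_{a\in[s/\Lambda,\Lambda s]}\Big|f_a(y)-\sqrt{s/a}\,f_s(y)\Big|\le\frac\Lambda{2c}\sqrt{J_s(y)}.
\]
Finally, if $b_s(x)$ is bounded, then \eqref{var} shows that $\nu_{x,s}(|f_s|>B)$ is small for large $B$, uniformly in $s$. This proves the claim.
\end{proof}

\subsection{From self-similarity to density $1/2$}

\begin{thm}\label{half}
For $\mu$-a.e.\ $x$ we have $\lim_{t\to0}u_t(x)=\frac12$.
\end{thm}

\begin{proof}
In this proof $s$ ranges over the dyadic times $T_{1/2}$. We first find arbitrarily small scales at which $b_s(x)$ is bounded, and then propagate this bound to larger scales.

\emph{Step 1: $\liminf_{s\to0}|b_s(x)|<\infty$ for $\mu$-a.e.\ $x$.} Let $L>0$ and $\delta=\Phi(-L)$. The functions $\big((u_s\vee\delta)\wedge(1-\delta)\big)-\delta$ converge to $(1-2\delta)1_E$ in $L^1$. By Lemma \ref{basic},
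\[
\liminf_{s\to0}\int_{\{|f_s|\le L\}}\rho_s\,dm\ge\liminf_{s\to0}\int_{\{|f_s|\le L\}}|\nabla u_s|\,dm\ge(1-2\delta)\mu(X).
\]
If $|b_s(x)|>L+2$, then $\nu_{x,s}(|f_s|>L)\ge\frac12$ by \eqref{var}. Therefore
\[
\limsup_{s\to0}\mu\big(|b_s|>L+2\big)\le2\limsup_{s\to0}\int_{\{|f_s|>L\}}\rho_s\,dm\le4\Phi(-L)\mu(X).
\]
Fatou's lemma and $L\to\infty$ give the claim.

\emph{Step 2.} For $\mu$-a.e.\ $x$ and all $B,\Lambda\ge2$ there is $s_0>0$ such that
\begin{equation}\label{step}
s<s_0,\ |b_s(x)|\le B\quad\Longrightarrow\quad|u_{s+a}(x)-\tfrac12|\le(B+2)\sqrt{s/a}\quad\forall a\in[s,\Lambda s].
\end{equation}
Indeed, along any sequence $s\to0$ with $|b_s(x)|\le B$, Proposition \ref{self} gives
\[
u_{s+a}(x)=\int\Phi(f_a)\,d\nu_{x,s}=\int\Phi\big(\sqrt{s/a}\,f_s\big)\,d\nu_{x,s}+o(1),
\]
uniformly in $a\in[s,\Lambda s]$. By \eqref{var}, the last integral differs from $\frac12$ by at most $\frac12(B+2)\sqrt{s/a}$. Since $\sqrt{s/a}\ge\Lambda^{-1/2}$, the error $o(1)$ is absorbed for small $s$.

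\emph{Step 3.} Fix $x$ as in Steps 1 and 2. Choose $B\ge6$ such that $|b_s(x)|\le B$ for arbitrarily small $s$. Choose an integer $k$ with $(B+2)2^{-k/2}\le\frac14$, put $\Lambda=4^k$, and take $s_0$ as in \eqref{step} with $e^{4\kappa\Lambda s_0}\le2$.

Suppose that $s<s_0$ and $|b_s(x)|\le B$. For $k\le l<2k$, apply \eqref{step} with $a=(2^{l+1}-1)s$, and then \eqref{six} with $t=2^ls$. This gives $|b_{2^ls}(x)|\le6\le B$. Every integer $\ge k$ is a sum of integers from $[k,2k)$, and the starting time $s$ can be taken arbitrarily small. By iteration, $|b_s(x)|\le6$ for \emph{all} dyadic $s<s_0$.

Now let $\Lambda\ge4$ be arbitrary. For small real $t>0$ choose a dyadic $s$ with $\Lambda s/2<t\le\Lambda s$, and apply \eqref{step} with $B=6$ and $a=t-s$. We obtain
\[
\limsup_{t\to0}|u_t(x)-\tfrac12|\le8\,(\Lambda/2-1)^{-1/2}.
\]
Letting $\Lambda\to\infty$ finishes the proof.
\end{proof}

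\section{The blow-up theorem}

For $g\in\T$ and a fixed point $x$ put $\xi_t^g=(g-g(x))/\sqrt{2t}$. The two facts about test functions that we need are proven in Lemmas \ref{comm} and \ref{clt} at the end of this section.

\subsection{From local Poincar\'e inequality to a Gaussian limit}

\begin{thm}\label{gauss}
Let $g\in\T$ and $q\in(0,1)\cap\Q$. For $\mu$-a.e.\ $x$, as $s\to0$ in $T_q$, we have $b_s(x)\to0$, and the law of $(f_s,\xi_s^g)$ under $\nu_{x,s}$ converges to the centered Gaussian law with covariance matrix
\[
\begin{pmatrix}1&\langle n_E,\nabla g\rangle(x)\\ \langle n_E,\nabla g\rangle(x)&|\nabla g|^2(x)\end{pmatrix}.
\]
\end{thm}

\begin{proof}
Let $g'\in\T_0$ and $\alpha=\langle n_E,\nabla g'\rangle$. By Lemma \ref{comm},
\[
\int\sum_{s\in T_q}P_s\Big(\frac{|\Gamma(u_s,g')-\rho_s^{\alpha\mu}|}{\rho_s}\Big)\,d\mu\le\sum_{s\in T_q}\big\|\Gamma(u_s,g')-\rho_s^{\alpha\mu}\big\|_1<\infty.
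\]
Together with Lemma \ref{diff}, this gives $\Gamma(u_s,g')/\rho_s\tox\alpha(x)$ for $\mu$-a.e.\ $x$. By \eqref{sharp},
\[
\Gamma(h_s,g')=\frac{\Gamma(u_s,g')}{\rho_s}\cdot\frac{\sqrt{2s}\,\rho_s}{I(u_s)}\tox\alpha(x),\qquad\Gamma(h_s)\tox1.
\]
Moreover $\Gamma(g')\tox|\nabla g'|^2(x)$ by Lemma \ref{clt}. All these functions are uniformly bounded, so
\[
P_s\big(\Gamma(h_s-g')\big)(x)\to|n_E-\nabla g'|^2(x).
\]
The mean of $\xi_s^{g'}$ tends to $0$ by Lemma \ref{clt}. Hence \eqref{E2}, applied to $h_s-g'$, yields
\[
\limsup_{s\to0}\big\|f_s-b_s(x)-\xi_s^{g'}\big\|_{L^2(\nu_{x,s})}\le|n_E-\nabla g'|(x).
\]
For $\mu$-a.e.\ $x$ this holds for all $g'\in\T_0$, and by \eqref{dense} the right hand side can be made arbitrarily small. By Lemma \ref{clt}, $(\xi_s^{g'},\xi_s^g)$ converges in law to the centered Gaussian vector whose covariance is the Gram matrix of $\nabla g',\nabla g$ at $x$. Therefore $(f_s-b_s(x),\xi_s^g)$ has the limit law in the statement.

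Let $b\in[-\infty,\infty]$ be a limit point of $b_s(x)$. Along the corresponding subsequence, $u_{2s}(x)=\int\Phi(f_s)\,d\nu_{x,s}$ tends to $\Phi(b/\sqrt2)$. By Theorem \ref{half}, $b=0$.
\end{proof}

\subsection{From the Gaussian limit to half-spaces}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Fix $x$ with $|\nabla g|(x)>0$ at which Proposition \ref{self}, Theorem \ref{gauss} and Lemma \ref{clt} hold for all rational $q$. Fix such a $q$ and put $\theta=q^{-2}-1$. For small real $t>0$ write $t=s+a$ with $s\in T_q$ and $q^2t<s\le qt$. Then $q^{-1}-1\le a/s\le\theta$.

Let $Y$ have law $\nu_{x,s}$ and, given $Y$, let $Y'$ have law $\nu_{Y,a}$. Then $Y'$ has law $\nu_{x,t}$. We compare the events
\[
A_1=\{Y'\in E\},\quad A_2=\{f_s(Y)>0\},\quad A_3=\{\xi_s^g(Y)>0\},\quad A_4=\{\xi_t^g(Y')>0\}.
\]
The quantity on the left of \eqref{angle} is $\mathbb P(A_1\sd A_4)$.

Given $Y$, the event $A_1$ has probability $\Phi(f_a(Y))$. By Proposition \ref{self},
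\[
\mathbb P(A_1\sd A_2)=\int\Phi\big(-\sqrt{s/a}\,|f_s|\big)\,d\nu_{x,s}+o(1).
\]
By Theorem \ref{gauss}, the upper limit of this as $t\to0$ is at most $\int\Phi(-|z|/\sqrt\theta)\varphi(z)\,dz$, which tends to $0$ as $q\to1$.

Next, \eqref{E2} and the bound on $P_ag-g$ in Lemma \ref{clt} give $\mathbb E|g(Y')-g(Y)|^2\le C'a$ and $\mathbb E|\xi_s^g(Y)|^2\le C'$, with $C'$ depending only on $\kappa$, $g$ and $x$. Hence $\mathbb E|\xi_t^g(Y')-\xi_s^g(Y)|^2\le4C'\theta$, and for every $\eta>0$
\[
\mathbb P(A_3\sd A_4)\le\nu_{x,s}\big(|\xi_s^g|\le\eta\big)+4C'\theta/\eta^2.
\]
The limit law of $\xi_s^g$ has no atom at $0$. So the upper limit of $\mathbb P(A_3\sd A_4)$ as $t\to0$ also tends to $0$ as $q\to1$.

Finally, two centered jointly Gaussian variables with correlation $\cos\omega$, $\omega\in[0,\pi]$, have opposite signs with probability $\omega/\pi$. By Theorem \ref{gauss}, $\mathbb P(A_2\sd A_3)$ therefore converges to the right hand side of \eqref{angle}. Letting $q\to1$ proves the claim.
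\end{proof}

\begin{proof}[Proof of Corollary \ref{wiener} (i)]
For $0\ne g\in X^*$, the blow-ups of $\{g>g(x)\}$ at $x$ converge in measure to $\{g>0\}$. Also, $m(\{g>0\}\sd H_x)$ equals the right hand side of \eqref{angle}. Hence $\limsup_{t\to0}m(E_{x,t}\sd H_x)$ is at most twice this number, for $\mu$-a.e.\ $x$ and all nonzero $g\in\T_0$. Now use \eqref{dense}.
\end{proof}

\begin{lma}\label{comm}
Let $g\in\T$ and $\alpha=\langle n_E,\nabla g\rangle$. There is a constant $C'$, depending on $g$ and $E$, such that
\[
\big\|\Gamma(u_t,g)-\rho_t^{\alpha\mu}\big\|_1\le C'\,t^{1/4}\qquad\forall t\le1.
\]
\end{lma}

\begin{proof}
In case (b) this follows from \eqref{commb}. In case (a), the bilinear form
\[
Q_t(v,w)=P_t\Gamma(v,w)-e^{-2\kappa t}\Gamma(P_tv,P_tw)
\]
is nonnegative a.e., by \eqref{E1}. Let $t\le\frac12$. By \eqref{sizes}, $\int Q_t(u_t,u_t)\,dm\le C't^{-1/2}$. Since $g\in\mathcal D(\Delta)$, we have $\int Q_t(g,g)\,dm\le C't$ and $\E(e^{-2\kappa t}P_tg-g)\le C't$. The Cauchy--Schwarz inequality gives
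\begin{align*}
\|P_t\Gamma(u_t,g)-\Gamma(u_{2t},g)\|_1&\le\|Q_t(u_t,g)\|_1+\|\Gamma(u_{2t},e^{-2\kappa t}P_tg-g)\|_1\\
&\le C't^{1/4}.
\end{align*}
Summing over dyadic scales and using that $P_t$ contracts $L^1$, we get
\[
\|P_{t-r}\Gamma(u_r,g)-\Gamma(u_t,g)\|_1\le C't^{1/4}\qquad\text{for }t\le1,\ r=2^{-k}t.
\]
For $\psi\in L^2\cap L^\infty$ we have $P_t\psi\in\Lip_b(X)\cap\F$. As $r\to0$,
\begin{align*}
\int\psi\,P_{t-r}\Gamma(u_r,g)\,dm&=-\int u_r\big(\Gamma(P_{t-r}\psi,g)+P_{t-r}\psi\,\Delta g\big)\,dm\\
&\to-\int_E\big(\Gamma(P_t\psi,g)+P_t\psi\,\Delta g\big)\,dm=\int\psi\,\rho_t^{\alpha\mu}\,dm.
\end{align*}
The last equality is \eqref{GG}, which extends to $P_t\psi$ because its averages in $t$ against smooth mollifiers belong to $\T$ and converge to it in $\F$ and boundedly pointwise. Taking the supremum over $|\psi|\le1$ proves the lemma.
\end{proof}

\begin{lma}\label{clt}
Let $g,g'\in\T$. Then $|P_tg-g|\le t\|\Delta g\|_\infty$ in case (a), and $|P_tg-g|\le t|g|$ in case (b). For $\mu$-a.e.\ $x$, as $t\to0$,
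\[
\Gamma(g,g')\tox\langle\nabla g,\nabla g'\rangle(x),
\]
and the law of $(\xi_t^g,\xi_t^{g'})$ under $\nu_{x,t}$ converges to the centered Gaussian law whose covariance is the Gram matrix of $\nabla g,\nabla g'$ at $x$.
\end{lma}

\begin{proof}
In case (b) everything is explicit from the formula for $\nu_{x,t}$. In case (a), if $v\in\mathcal D(\Delta)\cap C_b(X)$ and $\Delta v\in L^\infty$, then
\begin{equation}\label{dynkin}
P_tv-v=\int_0^tP_r\Delta v\,dr
\end{equation}
at every point, because both sides are continuous. This gives the first claim.

For quasi every starting point, a quasi-continuous function is a.s.\ continuous along the diffusion associated with $\E$ \cite[Chapter IV]{MR}. Since $\mu$ does not charge sets of capacity zero, this gives the second claim.

Fix $x$ at which the second claim holds for the pairs $(g,g)$, $(g,g')$ and $(g',g')$. Let $w$ be a linear combination of $g$ and $g'$, and put $c=|\nabla w|^2(x)$, $\beta=(2t)^{-1/2}$ and $\chi(r)=\int e^{i\beta(w-w(x))}\,d\nu_{x,r}$. Applying \eqref{dynkin} to $e^{i\beta w}-1$, we find for $r\le t$
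\[
\Big|\chi(r)-1+\beta^2c\int_0^r\chi\Big|\le\beta t\|\Delta w\|_\infty+\beta^2\int_0^tP_{r'}|\Gamma(w)-c|(x)\,dr'.
\]
The right hand side tends to $0$ as $t\to0$. By Gronwall's lemma, $\chi(t)\to e^{-c/2}$. Thus the characteristic functions converge.
\end{proof}

\section{The surface measure and rectifiability}

\subsection{From density $1/2$ to Federer's theorem}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Let $F\in\cP$ with $\lambda=\mu_F\ne0$, and put $\zeta=d\mu/d(\mu+\lambda)$. By Lemma \ref{diff}, for $(\mu+\lambda)$-a.e.\ $x$,
\begin{equation}\label{ratio}
\frac{\rho_t}{\rho_t+\rho_t^\lambda}\tox\zeta(x)\qquad\text{as }t\to0\text{ in }\Q.
\end{equation}

Consider first $\lambda$-a.e.\ $x$ with $\zeta(x)=0$. By \eqref{sharp} for $F$, we have $\nu_{x,t}(\sqrt{2t}\,\rho^\lambda_t>1)\to0$. So \eqref{ratio} gives $\sqrt t\,\rho_t\tox0$, and \eqref{E5} gives $\varphi(f_t)\tox0$. By \eqref{var}, $|b_t(x)|\to\infty$. By \eqref{cheb}, $\min\{u_t(x),1-u_t(x)\}\to0$ along rational times. Since $t\mapsto u_t(x)$ is continuous, it converges to $0$ or to $1$.

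On $\{\zeta>0\}$ we have $\lambda\ll\mu$, so $\lambda$-a.e.\ point there lies in $E^{1/2}$ by Theorem \ref{half}. As $F$ is arbitrary, this proves the first assertion. It also shows that $E^{1/2}=\{\zeta>0\}$ up to a $\lambda$-null set.

Next consider $\lambda$-a.e.\ $x$ with $0<\zeta(x)<1$. On this set $\mu$ and $\lambda$ are equivalent. Put $c=\zeta(x)/(1-\zeta(x))$ and $f_t^F=\Phi^{-1}(P_t1_F)$. By \eqref{ratio}, and by \eqref{sharp} for both sets,
\[
\varphi(f_s)/\varphi(f_s^F)\tox c\qquad\text{as }s\to0\text{ in }T_{1/2}.
\]
By Theorem \ref{gauss}, both $f_s$ and $f_s^F$ converge in law to a standard Gaussian variable $Z$. Hence $\varphi(Z)$ and $c\,\varphi(Z)$ have the same law, and $c=1$. So $\lambda=\mu$ on $\{0<\zeta<1\}$, while $\lambda(\zeta=1)=0$.

We have shown that $\mu_F(B\cap E^{1/2})\le\mu(B)$ for all Borel sets $B$ and all $F\in\cP$. By the minimality of $\cS$, it follows that $\cS(B\cap E^{1/2})\le\mu(B)$. The reverse inequality holds because $\mu\le\cS$ and $\mu$ is concentrated on $E^{1/2}$.
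\end{proof}

\begin{proof}[Proof of Corollary \ref{BV}]
By the coarea formula \cite{Mi,FH}, there is a countable dense set of levels $r$ such that $\{v>r\}$ or its complement belongs to $\cP$. For $\cS$-a.e.\ $x$ and all these $r$, the numbers $\nu_{x,t}(v>r)$ converge to a limit in $\{0,\frac12,1\}$, which is nonincreasing in $r$. Let $v^-(x)$ be the supremum of the levels with limit $1$, and $v^+(x)$ the infimum of those with limit $0$.
\end{proof}

\subsection{From dimension independent Harnack inequality to rectifiability}

\begin{proof}[Proof of Theorem \ref{main} (iv)]
We may assume $\eps\le\frac14$. Put $p=\Phi(\eps/4)-\frac12$ and choose $\delta\in(0,\eps]$ with $\delta+e\sqrt\delta\le p$. For $g\in\T_0$ and rational $t_0>0$ with $e^{2\kappa t_0}\le2$, let $S(g,t_0)$ be the set of points $x$ such that $|n_E-\nabla g|(x)\le\delta$ and, for all rational $t\le t_0$,
\begin{equation}\label{good}
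\nu_{x,t}\big(E\sd\{g>g(x)\}\big)\le\delta,\qquad\nu_{x,t}\big(0<\xi_t^g\le\eps/2\big)>p.
\end{equation}
If $|n_E-\nabla g|(x)\le\delta$, then the right hand side of \eqref{angle} is at most $\delta/2$, and $0<|\nabla g|(x)<2$. So by \eqref{dense}, \eqref{angle} and Lemma \ref{clt}, these countably many Borel sets cover $\mu$-almost all of $X$.

Let $x,y\in S(g,t_0)$ with $g(x)\le g(y)$ and $r=d(x,y)\in(0,\sqrt{t_0/2}\,]$. Choose a rational $t$ with $r\le\sqrt{2t}\le2r$. By \eqref{E3} and \eqref{good} at $y$,
\[
\nu_{x,t}\big(E\sd\{g>g(y)\}\big)\le e\sqrt\delta.
\]
Together with the first inequality in \eqref{good} at $x$, this gives
\[
\nu_{x,t}\big(g(x)<g\le g(y)\big)\le\delta+e\sqrt\delta\le p.
\]
The second inequality in \eqref{good} now forces $g(y)-g(x)\le\frac\eps2\sqrt{2t}\le\eps r$.

Split $S(g,t_0)$ into countably many pieces, on each of which $g$ takes values in an interval of length $\eps\sqrt{t_0/2}$. On each piece the same inequality holds trivially for $r>\sqrt{t_0/2}$. Finally, exhaust each piece by compact sets, up to a $\mu$-null set.
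\end{proof}

\begin{proof}[Proof of Corollary \ref{wiener} (ii)]
Apply Theorem \ref{main} (iv) with $\eps\le\min\{\frac14,\frac L2\}$, and let $(S,g)$ be one of the resulting pairs, with $S\neq\emptyset$. Then $|\nabla g|\ge\frac34$. Put $e=\nabla g/|\nabla g|$, and let $\Pi$ be the continuous projection onto $\ker g$ along $e$.

Suppose that $x,y\in S$ and $k=\Pi x-\Pi y\in H$. Then $x-y=k+\tau e$, where
\[
|\tau|=\frac{|g(x)-g(y)|}{|\nabla g|}\le\frac{4\eps}3\big(|k|_H+|\tau|\big),\qquad\text{so that}\qquad|\tau|\le2\eps|k|_H.
\]
Thus $S$ is the graph of a continuous $L$-Lipschitz function $\ell_0$ over the compact set $\Pi S$. For $z\in\ker g$ put
\[
\ell(z)=\inf_{z'\in\Pi S}\big(\ell_0(z')+L|z-z'|_H\big).
\]
This function extends $\ell_0$. It is lower semicontinuous, because $\Pi S$ is compact and $|\cdot|_H$ is lower semicontinuous on $X$. It is finite and $L$-Lipschitz on the Borel set $\Pi S+(H\cap\ker g)$, which is invariant under translations by $H\cap\ker g$. Redefining $\ell$ as $0$ off this set gives an $L$-Lipschitz hypersurface containing $S$.
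\end{proof}

\end{document}
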